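# Arthur's SL₂ modulo ℓ for definite unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dat's work on the Jacquet–Langlands correspondence modulo $\ell$ suggests that modular functoriality is governed by Arthur's $\mathrm{SL}_2$. In characteristic zero this $\mathrm{SL}_2$ is a global invariant. We prove that the order of nilpotence of the corresponding operator remains global modulo $\ell$. Take a mod $\ell$ automorphic form on the unitary group of a totally definite hermitian space of dimension $n$ over a CM field $F$. Then this order $h$ is the same at all split places prime to $\ell$, and the Galois representation of the form contains $h$ cyclotomic twists of one irreducible representation. No hypothesis is made on $\ell$, on the level or on the Galois image. The twists can be taken consecutive if $[F(\zeta_\ell):F]>n$. The first case of these statements gives, for these groups and with arbitrary ramification, the Ihara lemma conjectured by Clozel, Harris and Taylor.

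**Contents**

1. Statement of the results
2. Representations of $\mathrm{GL}_n$ and their height
3. Automorphic forms modulo $\ell$

## 1 Statement of the results

Fix a prime $\ell$ and put $k=\overline{\mathbb F}_\ell$.

### 1.1 Reminders on Arthur's SL₂

**1.1.1** *The local point of view.* Let $E$ be a $p$-adic field with $p\ne\ell$, and put $G_n=\mathrm{GL}_n(E)$. Let $\pi$ be an irreducible representation of $G_n$ over $k$ or $\overline{\mathbb Q}_\ell$. The orders of its successive highest derivatives form a partition $\lambda_\pi$ of $n$. The Langlands correspondence composed with the Zelevinsky involution attaches to $\pi$ a pair $(\tau^{\rm ss},N)$, and the Jordan type of $N$ is the transpose of $\lambda_\pi$.

Vignéras [Vig3] showed that this is the normalization which survives reduction modulo $\ell$. Dat [Dat1] found the same phenomenon for the Jacquet–Langlands correspondence. For a central division algebra $D$ of degree $n$ over $E$, he constructs a bijection ${}^z\mathrm{JL}$ from the irreducible $k$-representations of $D^\times$ to the superSpeh representations $\delta_r(\tau)$ of $G_n$. He concludes that a modular functoriality principle should be phrased in terms of Arthur's $\mathrm{SL}_2$.

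We call the number of parts of $\lambda_\pi$ the *height* of $\pi$ and denote it by $h(\pi)$. It is the least $h$ such that $N^h=0$. Thus $h(\pi)=1$ if and only if $\pi$ is generic, and $h(\delta_r(\tau))=r$. The height of a representation of finite length is the minimum of the heights of its irreducible subquotients.

**1.1.2** *The global point of view.* Let $F$ be a CM field, $F^+$ its maximal totally real subfield, $\mathbb A^\infty$ the finite adèles of $F^+$, and $\Gamma_F$ the absolute Galois group of $F$. Let $\mathbf G$ be the unitary group of a totally definite hermitian space of dimension $n$ over $F$. By a *split place* we mean a finite place $v\nmid\ell$ of $F$ that differs from its conjugate $\bar v$. It gives a factor $\mathbf G_v\simeq\mathrm{GL}_n(F_v)$ of $\mathbf G(\mathbb A^\infty)$. Put
$$[\mathbf G]=\mathbf G(F^+)\backslash\mathbf G(\mathbb A^\infty),\qquad \mathcal A(\mathbf G,R)=C^\infty([\mathbf G],R).$$

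**Fact.** *To each irreducible summand $\Pi$ of $\mathcal A(\mathbf G,\overline{\mathbb Q}_\ell)$ is attached a continuous semisimple representation $\rho_\Pi:\Gamma_F\to\mathrm{GL}_n(\overline{\mathbb Q}_\ell)$. At each split place $v$, its Frobenius-semisimplified Weil–Deligne representation is the Langlands parameter of $\Pi_v\otimes|\det|^{(1-n)/2}$.*

This combines base change ([Lab, Cor. 5.3], and [Shi] when $F^+=\mathbb Q$) with [MW], [CH] and [Car].

The base change of $\Pi$ is an isobaric sum of discrete representations, built from cuspidal representations and integers $d_i$. It follows that $h(\Pi_v)=\max d_i$ at every split place, and that $\rho_\Pi$ contains that many consecutive Tate twists of one representation. Nothing of this kind follows modulo $\ell$. Indeed, the reduction of a generic representation may have constituents of every height, and the trace formula does not tell which of them occur as subrepresentations.

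### 1.2 The ℓ-modular statements

Write $\mathcal A=\mathcal A(\mathbf G,k)$. It decomposes as $\bigoplus_{\bar\rho}\mathcal A_{\bar\rho}$, where $\bar\rho$ runs over semisimple representations $\Gamma_F\to\mathrm{GL}_n(k)$; see 3.1.1. For $f\in\mathcal A$ and a split place $v$, let $\pi_v(f)$ be the representation of $\mathbf G_v$ generated by $f$. It is admissible and finitely generated, hence of finite length. Put $h_v(f)=h(\pi_v(f))$, with $h(0)=\infty$.

**1.2.1** *Independence of the place.* The following result is proved in paragraph 3.1.4.

**Theorem.** *For every $f\in\mathcal A$, the height $h_v(f)$ does not depend on the split place $v$.*

We denote the common value by $h(f)$.

**1.2.2** *The Galois representation.* Let $\omega$ be the mod $\ell$ cyclotomic character, and write $\sigma(a)=\sigma\otimes\omega^a$. The next result is proved in paragraph 3.2.3.

**Theorem.** *Let $f\in\mathcal A_{\bar\rho}$ be non-zero and put $h=h(f)$. There exist an irreducible representation $\sigma$ of $\Gamma_F$ and integers $a_1,\dots,a_h$ such that*
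$$\sigma(a_1)\oplus\cdots\oplus\sigma(a_h)\subset\bar\rho .$$
*If $[F(\zeta_\ell):F]>n$, one can take $a_i=i$.*

For representations in the image of Dat's correspondence, this accounts for all of $\bar\rho$.

**Corollary.** *Suppose that a superSpeh representation $\delta_r(\tau)$ of $\mathbf G_v$ embeds in $\mathcal A_{\bar\rho}$. Then $\bar\rho=\sigma(a_1)\oplus\cdots\oplus\sigma(a_r)$ with $\sigma$ irreducible of dimension $n/r$. If $[F(\zeta_\ell):F]>n$, one can take $a_i=i$.*

**1.2.3** *Ihara's lemma.* Separating height $1$ from the other heights already gives the following.

**Corollary.** *Let $v$ and $w$ be split places above distinct places of $F^+$.*

*i) If $\pi_v\otimes\pi_w$ is an irreducible $\mathbf G_v\times\mathbf G_w$-subrepresentation of $\mathcal A$ and $\pi_w$ is generic, then $\pi_v$ is generic.*

*ii) If $\bar\rho$ is irreducible, every irreducible $\mathbf G_v$-subrepresentation of $\mathcal A_{\bar\rho}$ is generic.*

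These are the two forms of the conjecture of Clozel, Harris and Taylor [CHT, Conjecture B and §5.3], for the group $\mathbf G$. Weights and types away from $v$ are included, since a coefficient system over $k$ becomes trivial at a deeper level.

Sorensen [Sor] and Moss [Mos] have studied reformulations of the conjecture. The closest earlier results use the cohomology of Shimura varieties. Boyer [Boy1], [Boy2] obtains cases under additional hypotheses on $\ell$ and $\bar\rho$; in [Boy1] the restriction of $\bar\rho$ at $v$ is multiplicity free. Yang [Yan] treats the case where $\ell$ is banal at $v$, $\bar\rho$ is unramified at $v$ with regular semisimple Frobenius, $F_v$ is a non-trivial unramified extension of $\mathbb Q_p$, and a global genericity condition holds.

These authors, like [CHT], consider unitary groups of division algebras. Our proof uses the subgroups $\mathrm U(m)\subset \mathrm U(n)$, so it applies only to hermitian spaces.

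**1.2.4** *The method.* For Theorem 1.2.1 we restrict $f$ to $\mathrm U(n-t)$, in the manner of Burger and Sarnak [BS]; compare [Ven]. If $h_w(f)\le t$, some period of a translate of $f$ is non-zero, and a norm relation at an auxiliary place shows that its twists by characters of $\ell$-power order form a unit in a group ring. If $h_v(f)>t$, this unit is killed by a fixed non-zero polynomial in the class of a uniformizer at $v$. That is impossible when the class has large order.

Non-vanishing of twists was used to constrain local components by Luo, Rudnick and Sarnak [LRS]. The group ring elements are modelled on those of Mazur and Tate [MT], and Kriz and Nordentoft [KN] use such norm relations to propagate non-vanishing.

For Theorem 1.2.2 we add Taylor–Wiles places of the kind introduced by Thorne [Tho], but no deformation ring or Selmer group is needed. Large height at $v$ is ensured by a number of equations that does not depend on the added places. By Theorem 1.2.1 it implies equations at all other places. We show that these are too many unless $\bar\rho$ has the stated shape.

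Our arguments see only the largest Jordan block of $N$, and they leave the following open when $n\ge4$.

**Question.** If $\pi_v\otimes\pi_w$ is an irreducible subrepresentation of $\mathcal A$, is $\lambda_{\pi_v}=\lambda_{\pi_w}$?

## 2 Representations of GLₙ and their height

This section is local. We first describe the restriction from $G_n$ to $G_{n-t}$ according to whether the height exceeds $t$. We then study unramified vectors.

Let $\mathcal O$, $\varpi$ and $q$ be the ring of integers, a uniformizer and the residual cardinality of $E$. Put $K_n=\mathrm{GL}_n(\mathcal O)$ and $\nu=|\det|$, and let $N_n$ be the upper unitriangular group. We embed $G_m$ in the upper left corner of $G_n$. Fix a square root of $q$ in $\overline{\mathbb Z}_\ell$, with reduction $1$ if $q\equiv1 \pmod\ell$. Parabolic induction $\times$ and the Jacquet functors $r_{a,b}$ are normalized. Representations are smooth, with coefficients in $k$ unless otherwise stated.

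### 2.1 Derivatives and restriction

**2.1.1** *Reminders.* Fix a character $\psi$ of $E$ of conductor $\mathcal O$. We also write $\psi$ for the character $u\mapsto\psi(\sum u_{j,j+1})$ of $N_n$, and we put $\mathcal W_n=\mathrm{ind}_{N_n}^{G_n}\psi$ (compact induction).

For $0\le i\le n$, consider the group of those $u\in N_n$ whose upper left block of size $n-i$ is the identity, with its character $\psi(\sum_{j>n-i}u_{j,j+1})$. Up to a normalizing twist, the derivative $\pi^{(i)}$ is the corresponding space of twisted coinvariants. We use the following properties, valid for all smooth representations ([BZ, §§3–4], [Vig1, III.1]).

- **(D1)** Derivatives are exact and preserve finite length.
- **(D2)** $(\pi\times\pi')^{(i)}$ has a filtration with graded pieces $\pi^{(j)}\times\pi'^{(i-j)}$.
- **(D3)** $\pi|_{G_{n-1}}$ has a filtration with graded pieces $\nu^{1/2}\pi^{(i)}\times\mathcal W_{i-1}$ for $1\le i\le n$. The piece $i=n$ is a subrepresentation.

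**2.1.2** *The height.* For any representation $\pi$ of $G_n$, with $n\ge1$, let $h(\pi)$ be the least $t$ such that
$$\pi^{(i_1)\cdots(i_t)}\ne0\quad\text{for some } i_1,\dots,i_t\ge0 \text{ with sum } n .$$
If $\pi\neq0$ then $h(\pi)\le n$, by (D3).

This agrees with 1.1.1. By exactness it suffices to treat an irreducible $\pi$. Let $t$ be the number of parts of $\lambda_\pi$. The highest derivatives show that $h(\pi)\le t$. Conversely, $\pi$ is a subquotient of a product $\delta_{r_1}(\tau_1)\times\cdots\times\delta_{r_s}(\tau_s)$ with $\max r_j=t$, by the classification recalled in [Dat1, §2.2]. The only non-zero derivative of positive order of $\delta_r(\tau)$ is $\delta_{r-1}(\tau)$. So (D2) gives $h(\pi)\ge t$.

**2.1.3** *ℓ-free representations.* We call a representation of a closed subgroup of $G_n$ *$\ell$-free* if it is a free $k[C]$-module for every finite $\ell$-subgroup $C$.

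**Lemma.** *i) A representation is $\ell$-free if and only if its restriction to every compact subgroup is injective.*

*ii) $\mathcal W_n$ is $\ell$-free. Twists, derivatives and products $B\times B'$ of $\ell$-free representations are $\ell$-free.*

*Proof.* For $k[C]$-modules, being free, flat or injective are equivalent. This property therefore passes to direct summands and filtered colimits.

i) A compact subgroup $J$ has an open pro-$p$ subgroup, so a Sylow $\ell$-subgroup $C$ of $J$ is finite. Averaging over $J/C$ makes $B$ a direct summand of $\mathrm{Ind}_C^JB$, which is injective if $B$ is free over $k[C]$. Conversely, an injective $B$ is a direct summand of $C^\infty(J,B)$, which is free over $k[C]$.

ii) The unipotent group defining a derivative is an increasing union of pro-$p$ groups normalized by $C$. Hence, as a $k[C]$-module, $B^{(i)}$ is a filtered colimit of direct summands of $B$. The same argument applies to $\mathcal W_n$, which is a space of twisted coinvariants of $C_c^\infty(G_n)$. Characters are trivial on $C$, so twisting changes nothing.

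Finally, a finite $\ell$-subgroup of the parabolic subgroup embeds in the product of its projections to the two blocks. So $B\otimes B'$ is $\ell$-free for the parabolic subgroup. We conclude by i) and Mackey's formula, because induction preserves injectives. ∎

**2.1.4 Proposition.** *Let $\pi$ be a representation of $G_n$ of finite length, let $1\le t<n$, and put $m=n-t$.*

*i) $\pi|_{G_m}$ has a finite filtration with graded pieces $A\times B$. Here $A=\nu^{t/2}\pi^{(i_1)\cdots(i_t)}$ is a representation of some $G_a$ with $0\le a\le m$, and $B$ is an $\ell$-free representation of $G_{m-a}$. If $h(\pi)>t$, the pieces with $a=0$ vanish.*

*ii) Suppose $h(\pi)\le t$. For every character $\chi$ of $\mathcal O^\times$, there is a non-zero vector of $\pi$ on which $K_m$ acts by $\chi\circ\det$.*

*Proof.* i) Start from $A=\pi$, with $B$ the trivial representation of $G_0$, and restrict $t$ times. By (D3) and (D2), one restriction replaces $A\times B$ by the pieces
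$$\nu^{1/2}A^{(j)}\times\big(\nu^{1/2}B^{(j')}\times\mathcal W_{j+j'-1}\big),\qquad j+j'\ge1 .$$
The second factor is $\ell$-free by Lemma 2.1.3. The last assertion is the definition of the height.

ii) Let $\sigma$ be any representation of $G_r$ with $h(\sigma)\le s$, where $r,s\ge2$. Choose $i_1,\dots,i_s$ with sum $r$ such that $\sigma^{(i_1)\cdots(i_s)}\ne0$. We may assume $i_1\ge1$. Then $\sigma|_{G_{r-1}}$ has the subquotient $\nu^{1/2}\sigma^{(i_1)}\times\mathcal W_{i_1-1}$. Since $\mathcal W_j^{(j)}\ne0$, (D2) shows that the iterated derivative of this subquotient of orders $(i_1+i_2-1,i_3,\dots,i_s)$ is non-zero. Hence $h(\sigma|_{G_{r-1}})\le s-1$.

Applying this $t-1$ times gives $h(\pi|_{G_{m+1}})=1$. By (D3), $\pi|_{G_m}$ contains $\mathcal W_m$. The function $u\kappa\mapsto\psi(u)\chi(\det\kappa)$, supported on $N_mK_m$, is the required vector. ∎

The next argument goes back to the proof of the local functional equation in [JPSS]. Let $g\in G_m$ act on $k[X^{\pm1}]$ by multiplication by $X^{\mathrm{val}\det g}$.

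**2.1.5 Corollary.** *Suppose $h(\pi)>t$, and let $\tau$ be a representation of $G_m$ of finite length. Then the module of coinvariants $(\pi\otimes\tau\otimes k[X^{\pm1}])_{G_m}$ is killed by a non-zero polynomial $P\in k[X]$.*

*Proof.* Taking coinvariants is right exact. We may therefore replace $\pi$ by a piece $A\times B$, with $a\ge1$ and $A$ irreducible. The contragredient of an induced representation is induced from the contragredient. So, by Frobenius reciprocity, the invariant linear forms are the same as the $G_a\times G_{m-a}$-invariant forms on
$$A\otimes B\otimes r_{a,m-a}(\tau)\otimes k[X^{\pm1}],$$
compatibly with the action of $X$. The Jacquet module has finite length, and we may replace it by an irreducible subquotient. Then $\mathrm{diag}(\varpi 1_a,1_{m-a})$ acts by $cX^a$ for some $c\in k^\times$. Thus $cX^a-1$ kills the coinvariants. ∎

### 2.2 Unramified vectors

**2.2.1** *Reminders on Hecke algebras.* Let $I$ be the upper Iwahori subgroup and $I_1$ its pro-$p$ radical. Write $f\mapsto\bar f$ for the projection to the Jacquet module along the Borel subgroup. The following standard facts hold over $k$, $\overline{\mathbb Z}_\ell$ and $\overline{\mathbb Q}_\ell$ ([Vig1], [Vig2, II], [HKP]).

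- **(H1)** The map $f\mapsto\bar f$ is injective on $\pi^{I_1}$. The Hecke algebra of $I_1$ contains commuting invertible elements $x_1,\dots,x_n$ such that $\overline{x_jf}=\mathrm{diag}(1,\dots,\varpi,\dots,1)\bar f$, with $\varpi$ in position $j$.
- **(H2)** The $x_j$ preserve $\pi^I$. On this space, the operator $T_i$ attached to $s_i=(i,i+1)$ satisfies, for every Laurent polynomial $P$,
$$T_iP-s_i(P)T_i=(q-1)\frac{P-s_i(P)}{1-x_{i+1}/x_i}.$$
- **(H3)** The ring $\mathcal S_n$ of symmetric Laurent polynomials preserves $\pi^{K_n}$ and acts there as the spherical Hecke algebra. For $a+b=n$, the injection $\pi^{K_n}\to r_{a,b}(\pi)^{K_a\times K_b}$ and the isomorphism $(A\times B)^{K_n}\simeq A^{K_a}\otimes B^{K_b}$ are compatible with the inclusion $\mathcal S_n\subset\mathcal S_a\otimes\mathcal S_b$.

A character of $\mathcal S_n$ is given by a multiset of $n$ scalars, called its Satake parameters. The Satake parameters of a finite-dimensional module are those of the characters occurring in it.

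**2.2.2** *A norm relation.* Let $K_m^+$ be the first congruence subgroup of $K_m$. For a representation $\sigma$ of $G_m$, let $\mathrm{Tr}:\sigma^{K_m^+}\to\sigma^{K_m}$ be the sum over $K_m/K_m^+$. The following statement is a modular relative of the projectivity properties of restrictions studied in [ChS].

**Proposition.** *Suppose $q\equiv1\pmod\ell$. Let $\pi$ be a representation of $G_n$ of finite length, generated by $f\in\pi^{K_n}$. Let $\Lambda\subset k^\times$ be a finite set containing the Satake parameters of $\mathcal S_nf$. For $1\le m<n$ put*
$$\mathcal E_m=\prod_{\alpha\in\Lambda}\prod_{j=1}^m(x_j-\alpha)\in\mathcal S_m,$$
*and let it act through $\pi|_{G_m}$. Then $\mathcal E_m^Nf\in\mathrm{Tr}(\pi^{K_m^+})$ for $N$ large.*

*Proof.* Put $\hat H(\sigma)=\sigma^{K_m}/\mathrm{Tr}(\sigma^{K_m^+})$. This is the Tate cohomology group $\hat H^0(K_m/K_m^+,\sigma^{K_m^+})$. So the functor $\hat H$ is exact in the middle, and it vanishes on $\ell$-free representations.

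For a $k$-valued Haar measure we have $\mathrm{Tr}(\sigma^{K_m^+})=1_{K_m}*\sigma$. Moreover
$$[K_mgK_m](1_{K_m}*y)=1_{K_mgK_m}*y\in 1_{K_m}*\sigma .$$
Hence $\hat H$ takes values in $\mathcal S_m$-modules. It is thus enough to show that $\mathcal E_m$ is nilpotent on $\hat H(A\times B)$ for each piece in Proposition 2.1.4. If $a=0$, this group is zero. If $a\ge1$, then $\mathcal E_m=\mathcal E_a\otimes\mathcal E_{m-a}$, and by (H3) it suffices to show that $\mathcal E_a$ is nilpotent on $A^{K_a}$.

Let $z=\mathrm{diag}(\varpi,1,\dots,1)$. By the Iwasawa decomposition, $r_{1,n-1}(\pi)$ is generated by the image of $f$. On this image $z$ acts as $x_1$, which is a root of $\prod_j(X-x_j)\in\mathcal S_n[X]$. Since $z$ is central in the Levi subgroup, $\prod_{\alpha\in\Lambda}(z-\alpha)$ is nilpotent on $r_{1,n-1}(\pi)$. It is then nilpotent on $r_{1,a-1}(A)$, which is a quotient of that space. All normalizing twists are trivial here.

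Now let $y\in A^{K_a}$ be an eigenvector of $\mathcal S_a$, with parameters $y_1,\dots,y_a$. Its image in $r_{1,a-1}(A)$ is non-zero and is killed by $\prod_j(z-y_j)$. So some $y_j$ lies in $\Lambda$, and $\mathcal E_ay=0$. As $A^{K_a}$ is finite-dimensional, $\mathcal E_a$ is nilpotent on it. ∎

**2.2.3** *Equations imposed by the height.* A *$q$-segment of length $t+1$* is a multiset $\{y,qy,\dots,q^ty\}$ in $k^\times$. For a map $c:\{1,\dots,n\}\to\{1,\dots,t\}$ put
$$P_c=\prod_{i<j,\ c(i)\ge c(j)}(x_i-qx_j).$$
Let $\mathcal J_{t,q}$ be the set of homogeneous symmetric polynomials in the ideal of $k[x_1,\dots,x_n]$ generated by the $P_c$. It depends on $q$ only through its image in $k^\times$.

**Proposition.** *i) If $h(\pi)>t$, then $\mathcal J_{t,q}$ kills $\pi^{K_n}$.*

*ii) If a multiset of $n$ elements of $k^\times$ contains no $q$-segment of length $t+1$, then some element of $\mathcal J_{t,q}$ does not vanish on it.*

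*Proof.* i) Let $f\in\pi^{K_n}$. We show that $P_cf=0$ for every $c$.

Suppose first that $c$ is non-decreasing. Its fibres define a standard Levi subgroup $L$ with at most $t$ blocks. Since $h(\pi)>t$, the Jacquet module $r_L(\pi)$ has no $(N_n\cap L,\psi)$-coinvariants. So the image $f_L$ of $f$ satisfies
$$\int_{N_0}\psi(u)^{-1}uf_L\,du=0$$
for every large enough compact open subgroup $N_0$ of $N_n\cap L$.

For $g\in L$ we have $\overline{gf_L}=\phi_0(g)\bar f$, where $\phi_0:L\to k[x_1^{\pm1},\dots,x_n^{\pm1}]$ is the normalized spherical vector of the universal unramified principal series of $L$. Let $w_0$ be the longest Weyl element of $L$. The Casselman–Shalika formula [CS, Cor. 2.3 and Thm 5.4] says that, for $N_0$ large,
$$\int_{N_0}\psi(u)^{-1}\phi_0(w_0u)\,du=\prod_{i<j,\ c(i)=c(j)}(1-q^{-1}x_i/x_j).$$
This is an identity of Laurent polynomials over $\mathbb Z[1/p,\sqrt q,\mu_{p^\infty}]$, so it holds over $k$. Therefore $P_c\bar f=0$, and $P_cf=0$ by (H1).

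Next, $T_if=qf$. If $Pf=0$, apply (H2) to $f$ and multiply by $1-x_{i+1}/x_i$. This gives $(x_i-qx_{i+1})s_i(P)f=0$. When $c(i)>c(i+1)$ we have $P_c=(x_i-qx_{i+1})s_i(P_{c\circ s_i})$. The general case follows by induction on the number of inversions of $c$.

ii) Take any ordering $y=(y_1,\dots,y_n)$ of the multiset. Let $c(j)$ be the largest $r$ for which there is a chain $j_1<\dots<j_r=j$ with $y_{j_a}=qy_{j_{a+1}}$ for all $a<r$. By hypothesis $c(j)\le t$. If $i<j$ and $y_i=qy_j$, then $c(i)<c(j)$. Hence $P_c(y)\ne0$.

A general linear combination $P$ of the $P_c$ therefore vanishes at no ordering of the multiset. A suitable homogeneous component of $\prod_{w\in\mathfrak S_n}w(P)$ has the required property. ∎

**2.2.4** *Parahoric level.* This paragraph is a variant of [Tho, §5]. Suppose $q\equiv1\pmod\ell$. Fix $\alpha\in k^\times$, an integer $1\le d\le n$, and a quotient $\Delta$ of $\mathbb F_q^\times$ of $\ell$-power order. Put $L=G_d\times G_{n-d}$ and $W_L=\mathfrak S_d\times\mathfrak S_{n-d}$. Let $J_0\subset K_n$ be the standard parahoric subgroup of type $(d,n-d)$. Let $J_1$ be the kernel of the map $J_0\to\Delta$ given by the determinant of the first block.

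The $W_L$-invariant Laurent polynomials preserve $\pi^{J_i}$ for $i=0,1$. Over $\overline{\mathbb Q}_\ell$ this holds because $\pi^{J_i}\simeq r_L(\pi)^{J_i\cap L}$, and they act there through the Bernstein centre of $L$. It then holds for the torsion-free module $\overline{\mathbb Z}_\ell[G_n/J_i]$. Since this module represents the functor of $J_i$-invariants, it holds for every smooth $\overline{\mathbb Z}_\ell$-representation.

Suppose that $\pi^{I_1}$ is finite free over $k$ or $\overline{\mathbb Z}_\ell$. Let $\varepsilon$ be the projector onto the summand on which the residual eigenvalues of $x_1,\dots,x_d$ equal $\alpha$ and those of $x_{d+1},\dots,x_n$ differ from $\alpha$. This condition is $W_L$-invariant, so $\varepsilon$ is given by a $W_L$-invariant polynomial. Thus $\varepsilon$ preserves $\pi^{J_i}$, and it commutes with $\Delta=J_0/J_1$. It also acts on $\Pi^{J_i}$ when $\Pi$ is an integral irreducible $\overline{\mathbb Q}_\ell$-representation.

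**Lemma.** *i) Let $\pi$ be an admissible $k$-representation. Suppose that $\alpha$ has multiplicity $d$ among the parameters of each character occurring in $\pi^{K_n}$. Then $\varepsilon:\pi^{K_n}\to\varepsilon\pi^{J_0}$ is bijective.*

*ii) Let $\Pi$ be an integral irreducible $\overline{\mathbb Q}_\ell$-representation with $\varepsilon\Pi^{J_1}\ne0$. Then $\Delta$ acts on $\varepsilon\Pi^{J_1}$ by a single character $\eta$. If $\eta$ is extended to $E^\times$ by $\eta(\varpi)=1$, then $\Pi\simeq\eta\Pi_1\times\Pi_2$, with $\Pi_1$ and $\Pi_2$ unramified. The $d$ parameters of $\Pi_1$ reduce to $\alpha$, and those of $\Pi_2$ do not.*

*Proof.* i) Since $q=1$ in $k$, the operators $T_w$ define an action of $\mathfrak S_n$ on $\pi^I$, with $T_wP=w(P)T_w$. The trace map $\pi^{J_0}\to\pi^{K_n}$ is $\sum_wT_w$, summed over the minimal representatives of $\mathfrak S_n/W_L$.

The idempotents $w(\varepsilon)$ are pairwise orthogonal. Hence $\varepsilon\sum_wT_wy=y$ for $y\in\varepsilon\pi^{J_0}$. If $f\in\pi^{K_n}$, then $T_wf=f$, and the hypothesis gives $f=\sum_ww(\varepsilon)f=\sum_wT_w\varepsilon f$. So the trace is inverse to $\varepsilon$.

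ii) Let $\eta$ be a character of $\Delta$ occurring in $\varepsilon\Pi^{J_1}$. Then $r_L(\Pi)$ has an irreducible subquotient $\eta\Pi_1\otimes\Pi_2$ of the stated form. As $q\equiv1$, no character in the cuspidal support of the first factor differs by a power of $\nu$ from a character in that of the second.

By Zelevinsky's classification, $\Pi$ is a product $\Sigma_1\times\Sigma_2$ of irreducible representations with these two supports. By the geometric lemma, $\Sigma_1\otimes\Sigma_2$ is the only subquotient of $r_L(\Pi)$ with this support. So $\Sigma_1=\eta\Pi_1$ and $\Sigma_2=\Pi_2$. In particular $\eta$ is determined by the cuspidal support of $\Pi$. ∎

## 3 Automorphic forms modulo ℓ

We return to the notation of Section 1. An orthogonal basis of the hermitian space fixes the identifications $\mathbf G_v=\mathrm{GL}_n(F_v)$. Frobenius elements are geometric.

### 3.1 Independence of the place

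**3.1.1** *Hecke algebras.* Let $U\subset\mathbf G(\mathbb A^\infty)$ be a compact open subgroup. The set $[\mathbf G]/U$ is finite, so the formation of $\mathcal A(\mathbf G,R)^U$ commutes with change of $R$. If the projection of $U$ to some $\mathbf G_v$ is torsion-free, then $U$ acts freely on $[\mathbf G]$.

Let $u$ be a split place with $U\supset\mathrm{GL}_n(\mathcal O_u)$. By Fact 1.1.2, the characteristic polynomial of $\rho_\Pi(\mathrm{Fr}_u)$ is given by the action on $\Pi^U$ of
$$\prod_{j=1}^n\big(X-q_u^{(n-1)/2}x_j\big).\tag{1}$$
The Frobenius elements at split places outside any finite set are dense in $\Gamma_F$. So the $\overline{\mathbb Z}_\ell$-algebra of operators generated by the coefficients of (1) is a finite product of local rings, indexed by the semisimplified reductions $\bar\rho$ of the $\rho_\Pi$.

This gives the $\mathbf G(\mathbb A^\infty)$-stable decomposition according to $\bar\rho$, over $\overline{\mathbb Z}_\ell$ and over $k$. If $q_u\equiv1\pmod\ell$, the Satake parameters of $\mathcal A_{\bar\rho}^U$ at $u$ are the eigenvalues of $\bar\rho(\mathrm{Fr}_u)$.

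**3.1.2** *Auxiliary places.* Fix a split place $v$, and let $\mathbf T$ be the norm one torus of $F/F^+$. For a split place $u\ne v,\bar v$, let $T_0^u$ be the maximal compact subgroup of the part of $\mathbf T(\mathbb A^\infty)$ away from $u$. Let $C_u$ be the largest quotient of $\ell$-power order of the finite abelian group
$$\mathbf T(F^+)\backslash\mathbf T(\mathbb A^\infty)/T_0^u(1+\mathfrak p_u).$$
The map $\mathbf T_v=F_v^\times\to C_u$ is unramified. Let $c_u$ be the image of a uniformizer.

**Lemma.** *Let $L/F$ be a finite Galois extension, let $g_0\in\Gamma_F$ act trivially on $\mu_{\ell^\infty}$, and let $M$ be an integer. There are infinitely many split places $u$ such that $q_u\equiv1\pmod\ell$, the element $\mathrm{Fr}_u$ is conjugate to $g_0$ in $\mathrm{Gal}(L/F)$, and $c_u$ has order greater than $M$.*

*Proof.* Let $b$ generate a positive power of the ideal $\mathfrak p_v$, and put $\beta=b/\bar b\in\mathbf T(F^+)$. This is a unit outside $v,\bar v$, and its valuation at $v$ is non-zero. The extension $L(\mu_{\ell^\infty})/F$ has finite ramification index at $v$. So $\beta^{1/\ell^a}\notin L(\mu_{\ell^\infty})$ for some $a$. After changing $g_0$ by an element fixing $L(\mu_{\ell^\infty})$, we may assume that $g_0$ moves $\beta^{1/\ell^a}$.

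For $N\ge a$, Chebotarev's theorem gives infinitely many split $u$ whose Frobenius in $L(\mu_{\ell^N},\beta^{1/\ell^a})$ is conjugate to $g_0$. Then $q_u\equiv1\pmod{\ell^N}$, and $\beta$ is not an $\ell^a$-th power modulo $u$. The order of $\beta$ in $\mathbb F_{q_u}^\times$ is therefore divisible by $\ell^{N-a+1}$.

The units of norm one in $F$ are the roots of unity $\mu_F$. So the $\ell$-part of $\mathbb F_{q_u}^\times/\mu_F$ injects into $C_u$. Since the principal idèle $\beta$ is trivial in $C_u$, its component at $u$ maps to a power of $c_u$. Hence the order of $c_u$ is at least $\ell^{N-a+1}/|\mu_F|$, which exceeds $M$ for $N$ large. ∎

**3.1.3** *Vanishing of traces.* Let $1\le t<n$ and $m=n-t$. Let $\mathbf H\subset\mathbf G$ be the unitary group of the span of the first $m$ basis vectors. At each split place the inclusion $\mathbf H\subset\mathbf G$ becomes $G_m\subset G_n$. Restriction of functions is an $\mathbf H(\mathbb A^\infty)$-equivariant map $\mathrm{res}:\mathcal A\to\mathcal A(\mathbf H,k)$.

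**Proposition.** *Let $f\in\mathcal A$ satisfy $h_v(f)>t$. There are a finite set of places $S$ and an integer $M$ with the following property. If $u\notin S$ is split and $c_u$ has order greater than $M$, then*
$$\mathrm{res}(\mathrm{Tr}\,f')=0\quad\text{for all } f'\in\pi_u(f)^{K_m^+},$$
*where $\mathrm{Tr}$ is the trace of 2.2.2 at the place $u$.*

*Proof.* Choose a factorizable compact open subgroup $K\subset\mathbf H(\mathbb A^\infty)$ fixing $f$, with $K_v$ a torsion-free pro-$p$ group for the residue characteristic $p$ of $v$. Choose $S\supset\{v,\bar v\}$ such that $K_u=\mathrm{GL}_m(\mathcal O_u)$ for split $u\notin S$.

Let $\tau$ be the representation of $\mathbf H_v$ generated by the finite-dimensional space $\mathcal A(\mathbf H,k)^K$. It has finite length. Let $P$ be the polynomial given by Corollary 2.1.5 for $\pi_v(f)$ and $\tau$, and put $M=\deg P$. These choices do not depend on $u$.

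Let $u$ and $f'$ be as in the statement. Let $K'$ be obtained from $K$ by replacing $K_u$ with $K_m^+$. For $\phi\in\mathcal A(\mathbf H,k)^K$ put
$$\theta=\sum_{x\in[\mathbf H]/K'}f'(x)\,\phi(x)\,[\det x]\ \in k[C_u].$$
Since $K$ acts freely on $[\mathbf H]$, the augmentation of $\theta$ is
$$\sum_{x\in[\mathbf H]/K}(\mathrm{Tr}\,f')(x)\,\phi(x).$$
It suffices to prove that this vanishes for every $\phi$. As $k[C_u]$ is a local ring, we must show that $\theta$ is not a unit.

The groups $\mathbf G_u$ and $\mathbf G_v$ commute. So there is a $\mathbf G_v$-equivariant map $a\mapsto a'$ from $\pi_v(f)$ to $\pi_v(f')$ that sends $f$ to $f'$. Define a linear map $\pi_v(f)\otimes\tau\otimes k[X^{\pm1}]\to k[C_u]$ by
$$a\otimes b\otimes R\longmapsto\frac{R(c_u)}{[K_v:K_v'']}\sum_{x\in[\mathbf H]/K'^vK''_v}a'(x)\,b(x)\,[\det x],$$
where $K_v''\subset K_v$ is any open subgroup fixing $a$ and $b$. The index is a power of $p$, and the expression does not depend on $K''_v$. The map is $\mathbf H_v$-invariant, because $\mathbf H_v$ is unimodular and $[\det g]=c_u^{\mathrm{val}\det g}$ for $g\in\mathbf H_v$.

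This map sends $f\otimes\phi\otimes P$ to $P(c_u)\theta$. By Corollary 2.1.5, $P(c_u)\theta=0$. But $P(c_u)\neq0$, since the order of $c_u$ exceeds $\deg P$. Therefore $\theta$ is not a unit. ∎

**3.1.4** *Proof of Theorem 1.2.1.* By passing through a third place, it suffices to compare split places $v,w$ above distinct places of $F^+$. Suppose that $h_w(f)\le t<h_v(f)$ for an integer $t$. Then $f\ne0$ and $1\le t<n$. Let $m$ and $\mathbf H$ be as in 3.1.3.

Let $\Lambda$ be the set of all eigenvalues of all the matrices $\bar\rho(g)$, where $\bar\rho$ runs over the finitely many representations for which $f$ has a non-zero component in $\mathcal A_{\bar\rho}$. This set is finite. The group $\mathcal O_w^\times$ has $k$-valued characters of arbitrarily large order. Choose one, $\chi$, which takes a value $\alpha\notin\Lambda$.

By Proposition 2.1.4 ii), there is a non-zero $f_1\in\pi_w(f)$ on which $\mathrm{GL}_m(\mathcal O_w)$ acts by $\chi\circ\det$. By weak approximation, $\mathbf G(F^+)$ is dense in $\mathbf G_w$. So $f_1(g)\ne0$ for some $g\in\mathbf G(\mathbb A^\infty)$ with $g_w=1$. Put $f_2=gf_1$. Then $\mathrm{res}(f_2)\ne0$, and $\mathrm{GL}_m(\mathcal O_w)$ still acts on $f_2$ by $\chi\circ\det$. Moreover $\pi_v(f_2)$ is a quotient of $\pi_v(f)$, so $h_v(f_2)>t$.

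Choose $\bar\sigma:\Gamma_F\to\mathrm{GL}_m(k)$ such that $\mathrm{res}(f_2)$ has a non-zero component $\phi$ in $\mathcal A(\mathbf H,k)_{\bar\sigma}$. For $K^w$ small enough, the group $K^w\mathrm{GL}_m(\mathcal O_w)$ acts freely on $[\mathbf H]$. So $\phi$ lifts to a form in $\mathcal A(\mathbf H,\overline{\mathbb Z}_\ell)_{\bar\sigma}$ that transforms by the Teichmüller lift $\tilde\chi\circ\det$.

Hence $\bar\sigma$ is the reduction of some $\rho_\Sigma$, where $\Sigma_w$ is the twist of an unramified representation by an extension of $\tilde\chi$. By Fact 1.1.2, some $g_0$ in the inertia group at $w$ satisfies $\bar\sigma(g_0)=\alpha\cdot1_m$. This element acts trivially on $\mu_{\ell^\infty}$.

Let $S$ and $M$ be given by Proposition 3.1.3 for $f_2$. Enlarge $S$ so that $f_2$ is fixed by $\mathrm{GL}_n(\mathcal O_u)$ for all split $u\notin S$. Choose $u\notin S$ by Lemma 3.1.2, applied to $g_0$, $M$ and the field cut out by $\bar\sigma$. The Satake parameters of $f_2$ at $u$ lie in $\Lambda$. Propositions 2.2.2 and 3.1.3 then give, for $N$ large,
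$$\mathcal E_m^N\,\mathrm{res}(f_2)=\mathrm{res}(\mathcal E_m^Nf_2)=0 .$$
Thus $\mathcal E_m^N\phi=0$. However, all the Satake parameters of $\phi$ at $u$ equal $\alpha\notin\Lambda$, so $\mathcal E_m$ is invertible on $\mathcal S_m\phi$. This contradicts $\phi\neq0$. ∎

### 3.2 The Galois representation

**3.2.1** *An algebraic group attached to $\bar\rho$.* Put $\Theta=\bar\rho(\Gamma_{F(\zeta_\ell)})$, and let $\Theta'$ be the subgroup generated by its elements of order prime to $\ell$. For such an element and one of its eigenvalues, let $e$ be the spectral projector onto the eigenspace. It defines a cocharacter
$$\lambda_e(y)=1+(y-1)e .$$
Let $\mathcal G\subset\mathrm{GL}_n(k)$ be the group generated by the images of all the $\lambda_e$. It is closed and connected [Bor, 2.2], and it is normalized by $\bar\rho(\Gamma_F)$.

The group $\mathcal G$ contains $\Theta'$ and lies in the algebra spanned by $\Theta'$. So $k^n$ has the same submodules, with the same isomorphisms between them, for $\mathcal G$ and for $\Theta'$. By Clifford's theorem $k^n$ is semisimple, hence $\mathcal G$ is reductive.

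**Lemma.** *Suppose that every element of $\mathcal G$ has an eigenvalue of multiplicity at least $h$. Then some irreducible representation of $\Theta$ occurs in $k^n$ with multiplicity at least $h$.*

*Proof.* We use an argument of Serre [Ser, §3]. Let $T$ be a maximal torus of $\mathcal G$. Let $Y$ be the set of cocharacters of $T$ whose weights on $k^n$ lie in $\{0,1\}$. It is stable under the Weyl group, and each $\lambda_e$ is conjugate to an element of $Y$.

Let $a$ be a root. If $a$ were orthogonal to $Y$, so would be its whole irreducible component of the root system. Every $\lambda_e$ would then be trivial in the corresponding simple quotient of $\mathcal G$, which is absurd. So $\langle a,\lambda\rangle\ne0$ for some $\lambda\in Y$. For a weight $\mu$ of $k^n$ we get
$$|\langle\mu,a^\vee\rangle\langle a,\lambda\rangle|=|\langle\mu-s_a\mu,\lambda\rangle|\le1,$$
and hence $|\langle\mu,a^\vee\rangle|\le1$.

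Thus all weights of $k^n$ are minuscule. The weights of an irreducible constituent therefore form a single Weyl orbit and have multiplicity one. Non-isomorphic constituents have no weight in common.

The hypothesis, applied to a general element of $T$, gives a weight of multiplicity at least $h$. So some irreducible representation of $\mathcal G$, or equivalently of $\Theta'$, has multiplicity at least $h$. Finally, $\Theta/\Theta'$ is an $\ell$-group. By Green's theorem [Nav, Thm 8.11], each irreducible $k$-representation of $\Theta'$ occurs in exactly one irreducible representation of $\Theta$, and with multiplicity one. ∎

**3.2.2 Proposition.** *Suppose that $\mathcal A_{\bar\rho}$ contains $f\ne0$ with $h(f)>t\ge1$. Then, for all $g\in\Gamma_F$ and $y\in\mathcal G$, the eigenvalues of $\bar\rho(g)y$ contain an $\omega(g)$-segment of length $t+1$.*

*Proof.* Suppose this fails for some $g$ and $y$. Write $y=\lambda_{e_1}(y_1)\cdots\lambda_{e_s}(y_s)$ with $s\ge1$. Here $e_j$ is the projector of an element $g_j\in\Theta$ of order prime to $\ell$, for an eigenvalue $\alpha_j$ of multiplicity $d_j$.

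Regard symmetric polynomials as conjugation-invariant functions of matrices. An $\omega(g)$-segment is the same as an $\omega(g)^{-1}$-segment. So Proposition 2.2.3 ii) gives $\Phi\in\mathcal J_{t,\omega(g)^{-1}}$, of some degree $D$, with $\Phi(\bar\rho(g)y)\ne0$. In particular
$$\bar\Psi(Y_1,\dots,Y_s)=\Phi\big(\bar\rho(g)\lambda_{e_1}(Y_1)\cdots\lambda_{e_s}(Y_s)\big)$$
is a non-zero polynomial. Lift $\Phi$ to a homogeneous symmetric polynomial $\tilde\Phi$ over $\overline{\mathbb Z}_\ell$.

*Step 1: equations at one place.* Fix a split place $v$. Finitely generated smooth representations of $\mathbf G_v$ are noetherian [Dat2], so $\pi_v(f)$ is finitely presented. We can therefore find a factorizable compact open subgroup $U$ fixing $f$, with $U_v$ torsion-free and pro-$p$, and elements $L_1,\dots,L_c$ of the Hecke algebra of $U_v$, with two properties:

- each $L_i$ kills $f$;
- every $U_v$-fixed vector killed by all the $L_i$ generates a quotient of $\pi_v(f)$.

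Put $r=\dim\mathcal A_{\bar\rho}^U$ and $b=cr$. The integers $s$, $D$ and $b$ are now fixed.

*Step 2: auxiliary level.* Let $N\ge1$. The degree of $F(\mu_{\ell^N})/F(\zeta_\ell)$ is a power of $\ell$, so each $g_j$ lies in $\bar\rho(\Gamma_{F(\mu_{\ell^N})})$. By Chebotarev's theorem we can choose split places
$$u_{ij}\qquad(0\le i\le b,\ 1\le j\le s),$$
above distinct places of $F^+$, with $U_{u_{ij}}=\mathrm{GL}_n(\mathcal O_{u_{ij}})$ and $q_{u_{ij}}\equiv1\pmod{\ell^N}$, and having Frobenius elements $\varphi_{ij}\in\Gamma_F$ with $\bar\rho(\varphi_{ij})=g_j$.

At $u_{ij}$ apply 2.2.4 with $(\alpha_j,d_j)$ and the quotient of order $\ell^N$, and choose a generator $\delta_{ij}$ of that quotient. Let $U_1\subset U_0\subset U$ be obtained by using $J_1$ and $J_0$ at all these places. Let $\varepsilon$ be the product of the projectors. Put
$$\tilde M=\varepsilon\mathcal A(\mathbf G,\overline{\mathbb Z}_\ell)_{\bar\rho}^{U_1},\qquad M=\tilde M\otimes k=\varepsilon\mathcal A_{\bar\rho}^{U_1},$$
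$$R=k[U_0/U_1]=k[Z_{ij}]/(Z_{ij}^{\ell^N}),\qquad Z_{ij}=\delta_{ij}-1 .$$

The module $M$ is a direct summand of the free $R$-module $\mathcal A^{U_1}$, so it is free. Its invariants are $\varepsilon\mathcal A_{\bar\rho}^{U_0}$. By Lemma 2.2.4 i), applied one place at a time, $\varepsilon$ maps $\mathcal A_{\bar\rho}^U$ isomorphically onto them. Hence $M$ has rank $r$.

Let $\mathcal D$ be the kernel of $(L_1,\dots,L_c):M\to M^c$. It contains $\varepsilon f\ne0$. Every element of $\mathcal D$ has height greater than $t$ at $v$. By Theorem 1.2.1, the same is true at every split place.

*Step 3: elements of $R$ that kill $\mathcal D$.* Let $\mathbb T\subset\mathrm{End}(\tilde M)$ be generated by the coefficients of (1) at the split places $u$ with $U_1\supset \mathrm{GL}_n(\mathcal O_u)$. It is a finite local $\overline{\mathbb Z}_\ell$-algebra and it preserves $\mathcal D$. It embeds as a closed subring of $\prod_\Pi\overline{\mathbb Z}_\ell$, where $\Pi$ runs over the representations contributing to $\tilde M$. Write $\rho=(\rho_\Pi)_\Pi$.

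By density of Frobenius elements, the characteristic polynomial of each $\rho(g')$ has coefficients in $\mathbb T$. These coefficients are locally constant modulo $\ell\mathbb T$, and they reduce modulo the maximal ideal to those of $\bar\rho(g')$.

If $g'=\mathrm{Fr}_u$ and $\omega(g')=\omega(g)$, then $q_u=\omega(g)^{-1}$ in $k$. In that case (1) and Proposition 2.2.3 i) show that $\tilde\Phi(\rho(g'))$ kills $\mathcal D$. By density,
$$\tilde\Phi(\rho(g'))\,\mathcal D=0\qquad\text{for all } g'\in\Gamma_F \text{ with }\omega(g')=\omega(g).\tag{2}$$

By Hensel's lemma in $\mathbb T$, the projector $e_{ij}$ of $\rho(\varphi_{ij})$ for the eigenvalues reducing to $\alpha_j$ is a polynomial in $\rho(\varphi_{ij})$ with coefficients in $\mathbb T$. Amitsur's formula [Che, Lemma 1.12] expresses the characteristic polynomial of a linear combination of matrices, by universal integral polynomials, in terms of the scalars and the characteristic polynomials of products of these matrices. It follows that
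$$\Psi_i(Y_1,\dots,Y_s)=\tilde\Phi\Big(\rho(g)\prod_{j=1}^s\big(1+(Y_j-1)e_{ij}\big)\Big)$$
lies in $\mathbb T[Y_1,\dots,Y_s]$ and reduces to $\bar\Psi$. So one of its coefficients is a unit. Its degree in each variable is at most $D$.

Let $\gamma_{ij}$ be an inertia element at $u_{ij}$, in the same decomposition group as $\varphi_{ij}$, that corresponds to $\delta_{ij}$ by class field theory. By Lemma 2.2.4 ii), the Langlands parameter of $\Pi_{u_{ij}}$ has no monodromy. Inertia acts on it by $\eta$ on the part where the Frobenius eigenvalues reduce to $\alpha_j$, and trivially on the rest. By Fact 1.1.2,
$$\rho_\Pi(\gamma_{ij})=1+(\eta(\delta_{ij})-1)e_{ij},$$
and $\eta(\delta_{ij})$ is the scalar by which $\delta_{ij}$ acts on the $\Pi$-part of $\tilde M$. Therefore, as endomorphisms of $\tilde M$,
$$\Psi_i(\delta_{i1}^{a_1},\dots,\delta_{is}^{a_s})=\tilde\Phi\big(\rho(g\gamma_{i1}^{a_1}\cdots\gamma_{is}^{a_s})\big)$$
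for all integers $a_j$. Since $\omega(\gamma_{ij})=1$, these operators kill $\mathcal D$ by (2).

Let each $a_j$ run from $0$ to $D$, and apply Cramer's rule in each variable. We find that every coefficient of $\Psi_i$, multiplied by $\prod_jV(\delta_{ij})$, kills $\mathcal D$. Here
$$V(Y)=\prod_{0\le a<a'\le D}(Y^{a'}-Y^a)$$
is the Vandermonde determinant. Let $m_0$ be the order of vanishing at $1$ of the non-zero polynomial $V\in k[Y]$. It does not depend on $N$. Since $\Psi_i$ has a unit coefficient, we obtain
$$(Z_{i1}\cdots Z_{is})^{m_0}\,\mathcal D=0\qquad(0\le i\le b).\tag{3}$$

*Step 4: counting dimensions.* The dual $\mathcal D^\vee$ is non-zero and is the cokernel of a map $R^b\to R^r$. Choose a surjection $\mathcal D^\vee\to k$ of $R$-modules, and lift the composite $R^r\to k$ to a surjection $R^r\to R$. This shows that $\mathcal D^\vee$ has a quotient $Q=R/(z_1,\dots,z_b)$, with all $z_i$ in the maximal ideal.

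Put $\kappa=(b+1)s-b$. After lifting the $z_i$, the local ring $k[[Z_{ij}]]/(z_1,\dots,z_b)$ has dimension at least $\kappa$. Its associated graded ring thus contains a polynomial ring on $\kappa$ linear forms. Now $Q$ surjects onto the quotient of this local ring by the $\ell^N$-th power of its maximal ideal. Hence
$$\dim_kQ\ \ge\ \ell^{N\kappa}/\kappa!\,.$$

On the other hand, by (3), $Q$ is spanned by the monomials in which, for each $i$, at least one $Z_{ij}$ has exponent less than $m_0$. Hence
$$\dim_kQ\ \le\ \big(sm_0\,\ell^{N(s-1)}\big)^{b+1}=(sm_0)^{b+1}\,\ell^{N(\kappa-1)} .$$
The two bounds are incompatible for $N$ large. ∎

**3.2.3** *Proof of Theorem 1.2.2.* We may assume $h\ge2$, and we apply Proposition 3.2.2 with $t=h-1$.

Take first $g=1$. Every element of $\mathcal G$ then has an eigenvalue of multiplicity at least $h$. By Lemma 3.2.1, some irreducible representation of $\Gamma_{F(\zeta_\ell)}$ occurs at least $h$ times in $\bar\rho$.

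The group $\mathrm{Gal}(F(\zeta_\ell)/F)$ is cyclic of order prime to $\ell$, and its characters are the powers of $\omega$. By Clifford theory, an irreducible representation of $\Gamma_F$ has multiplicity-free restriction to $\Gamma_{F(\zeta_\ell)}$. Two irreducible representations whose restrictions share a constituent differ by a power of $\omega$. This proves the first assertion.

Now suppose that $d=[F(\zeta_\ell):F]>n$. Then $\ell>n$. We need two further properties of $\mathcal G$.

*(a) For each irreducible constituent $W$ of $k^n$ under $\Theta$, the map $\mathcal G\to\mathrm{GL}(W)$ is surjective.* Guralnick, Herzig and Tiep prove that, in an irreducible representation of a finite group of dimension less than $\ell$, the elements of order prime to $\ell$ span the endomorphism algebra [GHT, Thm 1.2]. So the projectors $e$ span $\mathrm{End}(W)$. They lie in the Lie algebra of the image of $\mathcal G$, and (a) follows.

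*(b) $\mathcal G$ contains the torus $\mathcal Z$ of automorphisms that are scalar on each $\Theta$-isotypic component.* The connected centre of $\mathcal G$ lies in $\mathcal Z$, and its dimension is the rank of the character group of $\mathcal G$. So it suffices to prove that the characters $\det_W$, for distinct $W$, are independent. Suppose $\prod_W\det_W^{m_W}=1$. As $\mathcal G$ is connected, we may assume that some $m_W$ is prime to $\ell$. Composing with $\lambda_e$ gives $\sum m_W\mathrm{tr}(e|W)=0$ for all $e$. Then $\sum m_W\mathrm{tr}_W$ vanishes on the elements of order prime to $\ell$, and hence on all of $\Theta$. This contradicts the linear independence of irreducible characters over $k$.

Choose $g\in\Gamma_F$ such that $\omega(g)$ has order $d$. Choose $y_0\in\mathcal G$ such that $g'=\bar\rho(g)y_0$ normalizes a Borel pair of $\mathcal G$. The sum $\xi$ of the positive coroots commutes with $g'$, and its centralizer in $\mathcal G$ is a torus. By (a) and [Bor, 11.14], its centralizer in $\mathrm{GL}(W)$ is also a torus. So the weights of $\xi$ on each $W$ have multiplicity one.

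Let $\sigma$ run over representatives of the constituents of $\bar\rho$ up to twist by powers of $\omega$. The restriction of $\sigma$ to $\Gamma_{F(\zeta_\ell)}$ is a sum of $r_\sigma$ distinct irreducible representations, which $g$ permutes cyclically. Moreover $r_\sigma$ divides $d$, and $\sigma(a)\simeq\sigma$ if and only if $d/r_\sigma$ divides $a$.

Each non-zero weight space of $\xi$ in $\sigma$, say of weight $j$, is thus a sum of $r_\sigma$ lines permuted cyclically by $g'$. The eigenvalues of $g'$ on it form a coset $c_{\sigma,j}\,\mu_{r_\sigma}$.

Let $z\in\mathcal Z$ act by a scalar $z_\sigma$ on all the twists of $\sigma$, and put $y=y_0\xi(x)z$. By (b), $y\in\mathcal G$. On the weight $j$ subspace of a constituent $\sigma(a)$, the eigenvalues of $\bar\rho(g)y$ are
$$z_\sigma\,x^j\,c_{\sigma,j}\,\omega(g)^{a'},\qquad a'\equiv a \pmod{d/r_\sigma}.$$
For general $x$ and $z_\sigma$, two eigenvalues belonging to different pairs $(\sigma,j)$ never have ratio $\omega(g)$. The segment of length $h$ given by Proposition 3.2.2 therefore belongs to a single pair. So, for some $\sigma$ and $a$, each of $\sigma(a+1),\dots,\sigma(a+h)$ occurs in $\bar\rho$.

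The $d/r_\sigma$ distinct twists of $\sigma$ have total dimension at least $d>n$, so they do not all occur. Hence $h<d/r_\sigma$, and the representations $\sigma(a+i)$ are pairwise non-isomorphic. Their direct sum is therefore contained in $\bar\rho$. ∎

### 3.3 Proof of the corollaries

**3.3.1** *Proof of Corollary 1.2.2.* A non-zero vector of $\delta_r(\tau)\subset\mathcal A_{\bar\rho}$ has height $r$. By Theorem 1.2.2, it suffices to show that $\bar\rho$ has length at most $r$.

Choose $U$ with $U_v$ pro-$p$ such that $\mathcal A^U_{\bar\rho}$ contains $\delta_r(\tau)^{U_v}\neq 0$. The Brauer–Nesbitt principle for the Hecke algebra of $U_v$ shows that $\delta_r(\tau)$ occurs in the reduction of $\Pi_v$, for some $\Pi$ such that $\rho_\Pi$ reduces to $\bar\rho$.

Vignéras' semisimple correspondence is compatible with reduction, and it matches supercuspidal representations with irreducible representations of the Weil group [Vig3]. The supercuspidal support of $\delta_r(\tau)$ has $r$ terms. So the restriction of $\bar\rho$ to the Weil group at $v$ has length $r$. ∎

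**3.3.2** *Proof of Corollary 1.2.3.* For i), let $f$ be a non-zero pure tensor in $\pi_v\otimes\pi_w$. Theorem 1.2.1 gives $h(\pi_v)=h_v(f)=h_w(f)=h(\pi_w)=1$.

For ii), a non-zero vector in a non-generic irreducible subrepresentation has height at least $2$. By Theorem 1.2.2, $\bar\rho$ then has at least two irreducible constituents. ∎
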